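\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\fix}{fix}

\begin{document}

\title{Characters of Inductive Limits of Symmetric Groups under Arbitrary Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the indecomposable characters of every inductive limit of finite products of symmetric or alternating groups whose degrees tend to infinity. The embeddings are arbitrary and the limit need not be simple. Each character vanishes outside a normal subgroup, on which it is a product of a sign, of Thoma characters, of measures $\mu_i(\Fix(g))$ of fixed point sets, and of one factor $\exp(-m(\supp(g)))$. The measure spaces are constructed from the character, and the group approximates the full groups of its actions on them. As applications, we list the characters of the full group of any aperiodic Bratteli diagram, and we classify the invariant random subgroups of all limits of products of alternating groups that have no finite or finitary alternating chief factor.
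\end{abstract}

\noindent{\small MSC: 20C32, 20F50, 37A20, 37B05.}

\section{Introduction}

The character theory of infinite locally finite groups begins with Thoma's description \cite{Thoma} of the indecomposable characters of the group $S(\infty)$ of finitary permutations. Vershik and Kerov \cite{VK} obtained these characters as limits of characters of the groups $S(n)$. When one changes the way in which each symmetric group is embedded in the next, the answer changes completely. For diagonal embeddings it was found by Leinen and Puglisi \cite{LP}, Goryachko and Petrov \cite{GP}, and Dudko \cite{Dudko}.

Dudko and Medynets \cite{DM13} studied block diagonal limits of \emph{products} of symmetric groups, that is, full groups of Bratteli diagrams. For a simple full group with finitely many ergodic measures on the path space, they showed that the indecomposable characters are the products of the functions $\mu(\Fix(g))$. They conjectured the form of the answer for all simple diagrams, and they have recently proved that conjecture \cite{DM26}. Both papers depend on the path space and on the minimality of the action. In another direction, Thomas \cite{Thomas}, building on his work with Tucker-Drob \cite{TT}, allowed arbitrary embeddings but only one alternating group at each level. Such a limit is automatically simple.

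In this paper we remove all these restrictions at once.

\begin{definition}\label{DefClass}
A group $G$ belongs to the class $\mathcal S$ if it is the union of a chain of finite groups $H_1\le H_2\le\cdots$ with
$$\prod_{v\in V_n}\Alt(\Omega_v)\le H_n\le\prod_{v\in V_n}\Sym(\Omega_v)\qquad\mbox{and}\qquad \min_{v\in V_n}|\Omega_v|\to\infty .$$
Nothing is assumed about the embeddings $H_n\to H_{n+1}$. If $H_n=\prod_v\Alt(\Omega_v)$ for all $n$, we call $G$ an \emph{alternating limit}.
\end{definition}

The commutator subgroup $D(G)$ of a group in $\mathcal S$ is an alternating limit. We allow $V_n=\emptyset$, so the trivial group is in $\mathcal S$.

Recall that a \emph{Thoma character} is given by non-increasing sequences $(\alpha_i)$, $(\beta_i)$ of non-negative numbers with $\sum\alpha_i+\sum\beta_i\le1$. Its value on a finitary permutation with $c_\ell$ cycles of length $\ell$ is
$$\theta(g)=\prod_{\ell\ge2}p_\ell^{\,c_\ell},\qquad p_\ell=\sum_i\alpha_i^\ell-\sum_i(-\beta_i)^\ell .$$
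We put $\theta(g)=0$ if $g$ has infinite support. We call $\theta$ \emph{reduced} if $\beta_1\le\alpha_1<1$. Up to multiplication by the sign, every Thoma character is trivial or reduced.

\begin{definition}\label{DefFull}
Let a countable group $N$ act on a standard $\sigma$-finite measure space $(X,m)$ preserving $m$, and put $M=D(N)$. The action is \emph{full} if the following hold.

(i) Almost every $M$-orbit is infinite, and $m(\supp(g))<\infty$ for all $g\in M$.

(ii) Let $a,b\in M$ and let $B$ be a set of finite measure with $B,aB,bB$ disjoint. Let $\gamma$ act by $z\mapsto az\mapsto bz\mapsto z$ for $z\in B$ and trivially elsewhere. Then $\inf_{h\in M}m\{z:hz\ne\gamma z\}=0$.

\noindent A full action has

\emph{type} (A) if $X$ is countable, $m$ is the counting measure and $M$ induces the finitary alternating group $\Alt(X)$;

\emph{type} (B) if $m$ is an $M$-ergodic probability measure;

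\emph{type} (C) if no $M$-invariant set has finite positive measure ($m=0$ is allowed).
\end{definition}

In type (B), condition (ii) says that $M$ is uniformly dense in the full group of its orbit equivalence relation, because that full group is simple \cite{Kechris}. Our main result is the following.

\begin{theorem}\label{ThmMain}
Let $G\in\mathcal S$. A function $\chi$ on $G$ is an indecomposable character if and only if there is a normal subgroup $N$, with $G/N$ centerless, such that $\chi=0$ outside $N$ and
\begin{equation}\label{EqMain}
\chi(g)=\rho(g)\,\prod_{j}\theta_j(g|_{Y_j})\,\prod_i\mu_i(\Fix(g))\;e^{-m(\supp(g))}\qquad\mbox{for }g\in N.
\end{equation}
Here $\rho:N\to\{\pm1\}$ is a homomorphism, the $\theta_j$ are reduced Thoma characters, and $Y_j$, $(X_i,\mu_i)$, $(X,m)$ carry actions of $N$ of types {\rm(A)}, {\rm(B)}, {\rm(C)} respectively. Each product may be empty, finite or countably infinite, and repetitions are allowed.
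\end{theorem}

A group in $\mathcal S$ does not come with a space to act on, so the theorem is also a statement about the structure of $G$. For example, let $G$ be simple and not isomorphic to $\Alt(\mathbb N)$. Then $G$ has an indecomposable character other than the trivial and the regular one exactly when it has a non-null action of type (B) or (C). In this sense the groups of \cite{DM13} and their infinite measure analogues are the model for all examples.

For block diagonal embeddings the actions can be named. The next theorem needs no minimality and no bound on the number of measures. A \emph{Radon} measure is one that is finite on compact sets.

\begin{theorem}\label{ThmBratteli}
Let $G$ be the full group of a Bratteli diagram all of whose tail classes are infinite. The indecomposable characters of $G$ are exactly the following functions. Choose an open invariant subset $U$ of the path space. Put $\chi(g)=0$ if $\supp(g)\not\subset U$, and define $\chi(g)$ by \eqref{EqMain} otherwise, where
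\begin{itemize}
\item $\rho:G\to\{\pm1\}$ is a homomorphism and the $\theta_j$ are reduced Thoma characters;
\item the $Y_j\subset U$ are tail classes meeting each compact subset of $U$ in a finite set;
\item the $\mu_i$ are ergodic invariant probability measures on $U$;
\item $m$ is an invariant Radon measure on $U$ with no invariant set of finite positive measure.
\end{itemize}
\end{theorem}

An \emph{invariant random subgroup} of $G$ is a conjugation invariant probability measure $\nu$ on the compact space $\Sub(G)$ of subgroups. It defines the character $\chi_\nu(g)=\nu\{K:g\in K\}$. Vershik \cite{Vershik} asked for which groups all characters come from non-free actions. We prove an exact correspondence, which extends results of \cite{TT,Thomas,DM19} and the results on AF full groups in \cite{Zheng,DM26}.

\begin{theorem}\label{ThmIRS}
Let $G$ be an alternating limit none of whose normal subgroups maps onto $\Alt(\mathbb N)$. Then $\nu\mapsto\chi_\nu$ is an affine bijection from the invariant random subgroups of $G$ onto its characters.

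The ergodic invariant random subgroups are obtained as follows. Take a normal subgroup $N$, actions $(X_i,\mu_i)$ of $N$ of type {\rm(B)}, and an action $(X,m)$ of type {\rm(C)}. Choose independently a $\mu_i$-random point in each $X_i$ and a Poisson configuration of intensity $m$ in $X$. The random subgroup is the pointwise stabilizer in $N$ of all the chosen points.
\end{theorem}

The paper is arranged as follows. Section \ref{SecPrelim} collects facts about normal subgroups and characters. In Section \ref{SecAlt} we show that an irreducible character of a large alternating group is close either to a Thoma character or, with small \emph{relative} error, to a power of the proportion of fixed points. The averaging over conjugates used there is adapted from \cite{DM13}.

Section \ref{SecFull} contains the construction that replaces the path space. If a length function on $G$ is asymptotically additive on disjoint permutations, then it is the measure of the support in a full action. For one alternating factor, a related phenomenon (``almost diagonal'' limits) was discovered by a different method in \cite{TT}.

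In Section \ref{SecFormula} we split a character into prime factors and an infinitely divisible factor, and identify each of them. The splitting is modelled on Khinchin's factorization of probability laws, in the abstract form of Kendall \cite{Kendall}. Section \ref{SecIndec} proves that the functions \eqref{EqMain} are indecomposable and completes the proof of Theorem \ref{ThmMain}. Theorems \ref{ThmIRS} and \ref{ThmBratteli} are proved in Sections \ref{SecIRS} and \ref{SecBratteli}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Inductive limits}

Let $G\in\mathcal S$. We put $d_v=|\Omega_v|$ and, after discarding finitely many levels, assume that $d_v\ge8$ for all $v$. The coordinates of $g\in H_n$ are denoted by $g_v$. For a permutation $g$ of a finite set, $\fix(g)$ is the proportion of points that it fixes.

\begin{lemma}\label{LemNormal}
Let $G\in\mathcal S$.

(1) A subgroup $N$ normalized by $D(G)$ is normal in $G$. There are sets $W_n\subset V_n$ with
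$$\prod_{v\in W_n}\Alt(\Omega_v)\le N\cap H_n\le\prod_{v\in W_n}\Sym(\Omega_v).$$
Thus $N\in\mathcal S$, and $D(N)=N\cap D(G)$ is an alternating limit with the chain $D(N\cap H_n)$.

(2) If $N$ is normal, $g\in N$ and $n$ is large, then the conjugates of $g$ under $H_n$ and under $D(N\cap H_n)$ are the same. They include $g^{-1}$.

(3) An alternating limit has no non-trivial finite-dimensional unitary representation and no proper subgroup of finite index.

(4) Every normal subgroup $M$ of $D(G)$ equals $D(N)$ for a normal subgroup $N$ of $G$ with $G/N$ centerless. If a quotient $G/N$ is centerless, then its non-trivial conjugacy classes are infinite.
\end{lemma}

\begin{proof}
For $g\in H_n$, the commutators $[g,x]$ with $x\in D(H_n)$ generate a normal subgroup of $D(H_n)$, namely
$$P_n(g)=\prod_{v:\,g_v\ne e}\Alt(\Omega_v).$$
This group contains $[g,x]$ for all $x\in H_n$. Statement (1) follows.

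(2) The cycles of $g_v$ have length at most the order of $g$. For large $n$, each $g_v$ therefore has two cycles of the same length, counting fixed points as cycles, and so commutes with an odd permutation. Hence all elements with the same cycle types as $g$ are conjugate to $g$ under $P_n(g)\le D(N\cap H_n)$.

(3) The least dimension of a non-trivial representation of $\Alt(d)$ tends to infinity with $d$.

(4) Put $N=\{g:[g,D(G)]\subset M\}$. If $g\in N\cap D(H_n)$, then $g\in P_n(g)\le M$. Hence $N\cap D(G)=M$. If $[g,G]\subset N$, then $[g,G]\subset M$ and $g\in N$. So $G/N$ is centerless.

For the last assertion, suppose that $gN$ has a finite class in $G/N$. By (3), $[g,D(G)]\subset N$. Then $P_n(g)\le N$ for all large $n$, and $gN$ is central.
\end{proof}

\begin{lemma}\label{LemFinitary}
Suppose that an alternating limit acts transitively, by finitary permutations, on a set $Y$ with more than one point. Then $Y$ is infinite and the image $Q$ is $\Alt(Y)$.
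\end{lemma}

\begin{proof}
By Lemma \ref{LemNormal}, $Y$ is infinite and every normal subgroup of $Q$ with finite orbits is trivial. A proper block is finite, since some finitary permutation moves it off itself. So $Q$ acts faithfully on every system of proper blocks. In particular, no proper block contains the support of a non-trivial element of $Q$.

The union of an infinite strictly increasing chain of proper blocks would be an infinite block, hence $Y$, and some member of the chain would contain such a support. Therefore there is a maximal proper block. The group $Q$ is perfect and acts primitively on the translates of this block. By the Jordan--Wielandt theorem, an infinite primitive group of finitary permutations contains the alternating group \cite[Section 8.3]{DixMor}. So $Q$ is the alternating group of the block system. The stabilizer of a block is then infinite and simple, and it is transitive on that finite block. Hence the block is a point.
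\end{proof}

\subsection{Characters}

A \emph{character} is a positive-definite class function with $\chi(e)=1$. Irreducible characters of finite groups are also normalized in this way. The characters of a countable group form a Choquet simplex, and they are closed under products and pointwise limits. A character is \emph{indecomposable} if it is an extreme point. Equivalently, its GNS representation $\pi$ generates a factor; see \cite[Chapter 11]{BH}.

By Lemma \ref{LemNormal}(2), characters of $G\in\mathcal S$ are real. Since $2(1-\chi(g))=\|\pi(g)-1\|_2^2$, the function $(1-\chi)^{1/2}$ is subadditive. Any sequence of characters of the groups $H_n$ has a subsequence that converges pointwise to a character of $G$.

For $h\in H_n$, let $h^{(n)}$ be a uniformly random $H_n$-conjugate of $h$. The following facts are standard. The second is a form of the ergodic method of \cite{VK}.

\begin{lemma}\label{LemErgodic}
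(1) A character $\chi$ of $G$ is indecomposable if and only if $\mathbb E\,\chi(gh^{(n)})\to\chi(g)\chi(h)$ for all $g,h\in G$.

(2) Let $\chi$ be indecomposable, and write $\chi|_{H_n}=\sum_\tau w_n(\tau)\tau$ with $\tau$ irreducible. There are sets $T_n$ with $w_n(T_n)\to1$ and $\max_{\tau\in T_n}|\tau(g)-\chi(g)|\to0$ for each $g\in G$.
\end{lemma}

\begin{proof}
(1) The averages $\mathbb E\,\pi(h^{(n)})$ converge in $\|\cdot\|_2$ to the orthogonal projection of $\pi(h)$ onto the center of $\pi(G)''$. The condition says that all these projections are scalars.

(2) Extend each $\tau$ by zero, and regard $w_n$ as a probability measure on the compact space of functions from $G$ to the unit disc. Every weak limit point of $(w_n)$ is carried by characters and has barycenter $\chi$. So it is the point mass at $\chi$. A diagonal argument gives the sets $T_n$.
\end{proof}

A reduced Thoma character satisfies $|p_\ell|\le\alpha_1^{\ell-1}$ and $p_\ell\ge-\beta_1\ge-1/2$. Hence
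\begin{equation}\label{EqThoma}
|\theta(g)|\le\alpha_1^{|\supp(g)|/2}\qquad\mbox{and}\qquad\theta(g)\ge-1/2 .
\end{equation}
The second inequality shows that the products in \eqref{EqMain} converge, possibly to zero, and do not depend on the order of the factors.

\section{Characters of Large Alternating Groups}\label{SecAlt}

Every irreducible character $\tau$ of $\Alt(d)$ occurs in the restriction of a character $\tau_\lambda$ of $\Sym(d)$ whose diagram satisfies $\lambda_1\ge\lambda_1'$. We put $k(\tau)=d-\lambda_1$. The functions $\tau$ and $\tau_\lambda$ agree on elements with at least two fixed points. If $\lambda\ne\lambda'$, they agree on all of $\Alt(d)$.

We use the theorem of Vershik and Kerov \cite{VK}: if $|\lambda|=d\to\infty$, $\lambda_i/d\to\alpha_i$ and $\lambda_i'/d\to\beta_i$ for all $i$, then $\tau_\lambda$ converges pointwise on $S(\infty)$ to the Thoma character with these parameters.

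\begin{lemma}\label{LemLarge}
Let $\tau_n$ be irreducible characters of $\Alt(d_n)$, where $d_n\to\infty$ and $k(\tau_n)\ge\delta d_n$ for some $\delta>0$. There is a reduced Thoma character $\theta$ such that, along a subsequence,
$$\max_{g\in\Alt(d_n)}|\tau_n(g)-\theta(g)|\to0 .$$
\end{lemma}

\begin{proof}
Pass to a subsequence along which all row and column frequencies converge. The resulting $\theta$ has $\beta_1\le\alpha_1\le1-\delta$. The Vershik--Kerov theorem handles elements of bounded support. By \eqref{EqThoma}, it remains to show that $\tau_n(g_n)\to0$ whenever $|\supp(g_n)|\to\infty$.

Fix $r\ge1$ and write $g=g_n$. There is a set $C$ of size at least $|\supp(g)|/3$ with $gC\cap C=\emptyset$. For large $n$, choose $t_1,\dots,t_r$ with disjoint supports in $C$, each a product of $2r$ disjoint transpositions. Put $f_i=t_igt_i=x_ig$, where $x_i=t_i\cdot gt_ig^{-1}$. For $i\ne j$, the element $f_if_j^{-1}=x_ix_j$ is a product of $8r$ disjoint transpositions. The Cauchy--Schwarz inequality gives
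$$|\tau_n(g)|^2=\Big|\frac1r\sum_i\tau_n(f_i)\Big|^2\le\frac1{r^2}\sum_{i,j}\tau_n(f_if_j^{-1})\le\frac1r+(1-\delta)^{8r}+o(1).$$
Since $r$ is arbitrary, the lemma follows.
\end{proof}

The next estimate will be summed over an unbounded number of factors. This is why the error has to be relative.

\begin{lemma}\label{LemSmall}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\tau$ is an irreducible character of $\Alt(d)$ and $k=k(\tau)\le\delta d$, then
$$|\tau(g)-\fix(g)^k|\le\varepsilon\,(1-\fix(g)^k)\qquad\mbox{for all }g\in\Alt(d).$$
\end{lemma}

\begin{proof}
We may assume that $k\ge1$ and $\kappa=k/d\le1/4$. Then $\tau$ is the restriction of $\tau_\lambda$.

\smallskip
{\it Claim. $|\tau_\lambda(g)-\fix(g)^k|\le8\kappa$ for all $g\in\Sym(d)$.}

Let $\bar\lambda$ be $\lambda$ without its first row. Induce the product of the trivial representation of $\Sym(d-k)$ and the representation $\bar\lambda$ of $\Sym(k)$ to $\Sym(d)$, and let $I$ be the normalized character of the result. By Pieri's rule this representation contains $\lambda$. By the hook formula, the ratio of the two dimensions is
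$$\prod_{j\le k}\Big(1+\frac{\bar\lambda_j'}{d-k-j+1}\Big)^{-1}\ge1-\frac k{d-2k}\ge1-2\kappa .$$
Hence $|I-\tau_\lambda|\le4\kappa$.

Let $a$ be the proportion of $k$-element sets that $g$ fixes pointwise. Let $b$ be the proportion that are $g$-invariant but not fixed pointwise. The formula for induced characters gives $|I(g)-a|\le b$.

In each set $A$ of the second kind choose a point $x$ moved by $g$. For $y\notin A$ put $A'=(A\setminus\{x\})\cup\{y\}$. Then $x\in gA'\setminus A'\subset\{x,gy\}$. So a given $A'$ arises from at most two points $x$ and at most $k$ points $y$. Therefore $b(d-k)\le2k$, and $b\le8\kappa/3$.

Finally, with $f=\fix(g)$ we have $a=\prod_{0\le j<k}\max\{0,f-(1-f)j/(d-j)\}$. Hence
$$0\le f^k-a\le kf^{k-1}(1-f)\cdot\frac k{d-k}\le\frac k{d-k}\le\frac{4\kappa}3 .$$
The three errors add up to $8\kappa$. This proves the claim.

\smallskip
Suppose that the lemma fails for sequences $\tau_n$, $g_n$ with $\kappa_n\to0$. Then $d_n\to\infty$. Note that
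\begin{equation}\label{EqLower}
1-\fix(g)^k\ge\tfrac12\min\{1,\kappa|\supp(g)|\}.
\end{equation}
By the claim, the numbers $|\supp(g_n)|$ must be bounded. So we may assume that $g_n=g\ne e$ is a fixed element of $\Alt(\mathbb N)$.

For each $h\in\Alt(\mathbb N)$ we have $(1-\fix(h)^{k_n})/\kappa_n\to|\supp(h)|$. By the claim, along a subsequence $(1-\tau_n)/\kappa_n$ converges pointwise to a function $L$ of the cycle type, and $\big|L(h)-|\supp(h)|\big|\le8$.

Since $\tau_n$ is irreducible, $\tau_n(h)\tau_n(h')$ is the average of $\tau_n(hxh'x^{-1})$ over $x\in\Alt(d_n)$. These products have only finitely many cycle types. With probability tending to one, $h$ and $xh'x^{-1}$ have disjoint supports. It follows that $L$ is additive on permutations with disjoint supports. Applying the bound $8$ to a product of $r$ disjoint copies of $g$ and letting $r\to\infty$, we get $L(g)=|\supp(g)|$. Thus $(1-\tau_n(g))/(1-\fix(g)^{k_n})\to1$, a contradiction.
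\end{proof}

Let $G$ be an alternating limit and let $F\le H_n$. Denote by $Z_v(F)$ the set of points of $\Omega_v$ moved by $F$, and put
$$V_n(F)=\{v\in V_n:Z_v(F)\ne\emptyset\},\qquad A_n(F)=\prod_{v\in V_n(F)}\Alt(Z_v(F)).$$
Then $F\le A_n(F)\le H_n$. These groups take the place of the local subgroups of \cite{DM13}.

For an irreducible character $\tau(h)=\prod_v\tau_v(h_v)$ of $H_n$, put
$$\Phi_\tau(h)=\prod_v\fix(h_v)^{k(\tau_v)} .$$
A sequence of sets $T_n$ of irreducible characters of $H_n$ is called \emph{$F$-small} if $k(\tau_v)/d_v\to0$ uniformly in $\tau\in T_n$ and $v\in V_n(F)$.

\begin{corollary}\label{CorSmall}
If $(T_n)$ is $F$-small, then $\tau(h)-\Phi_\tau(h)\to0$ uniformly in $\tau\in T_n$ and $h\in A_n(F)$.
\end{corollary}

\begin{proof}
Fix $\varepsilon\le1/2$ and put $u_v=1-\fix(h_v)^{k(\tau_v)}$. For large $n$, Lemma \ref{LemSmall} gives $|\tau_v(h_v)-(1-u_v)|\le\varepsilon u_v$ for all $v$. In particular, $|\tau_v(h_v)|\le1-u_v/2$. Replacing one factor at a time, we get
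$$|\tau(h)-\Phi_\tau(h)|\le2\varepsilon\sum_v\frac{u_v}2\prod_{w\ne v}\Big(1-\frac{u_w}2\Big).$$
The sum is the probability that exactly one of a family of independent events occurs, so it is at most one.
\end{proof}

\section{Construction of Full Actions}\label{SecFull}

In this section $G$ is a non-trivial alternating limit.

\begin{definition}\label{DefLinear}
A function $\psi:G\to[0,\infty)$ is \emph{asymptotically linear} if there are weights $c_{n,v}\ge0$, $v\in V_n$, such that for every finite subgroup $F$
$$\max_{h\in A_n(F)}\Big|\psi(h)-\sum_{v\in V_n}c_{n,v}|\supp(h_v)|\Big|\to0 .$$
\end{definition}

The uniformity over the growing groups $A_n(F)$ is the essential point.

The space $X=\Sub(G)\setminus\{G\}$ is locally compact and is covered by the compact open sets $\{K:g\notin K\}$. The group $G$ acts on it by conjugation. Given weights as above, let $m_n$ be the measure on $X$ that puts mass $c_{n,v}$ on the stabilizer $(H_n)_\omega$ of each point $\omega\in\Omega_v$. This measure is $H_n$-invariant, and $m_n\{K:g\notin K\}\to\psi(g)$. So a subsequence converges vaguely to a $G$-invariant Radon measure $m$ with
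\begin{equation}\label{EqMeasure}
m\{K:g\notin K\}=\psi(g).
\end{equation}

\begin{proposition}\label{PropFull}
The action of $G$ on $(X,m)$ is full, and $\psi(g)=m(\supp(g))$ for all $g\in G$.
\end{proposition}

\begin{proof}
(1) Let $F$ be one of the groups $H_j$. For $n\ge j$ write $A=A_n(F)$ and $Z_v=Z_v(F)$, and let $Z$ be the disjoint union of the sets $Z_v$, $v\in V_n(F)$. Each of these sets has at least $8$ points. Let $E_n$ be the set of $K\in X$ such that $K\cap A$ is neither $A$ nor the stabilizer $A_\omega$ of a point $\omega\in Z$. We first prove that
\begin{equation}\label{EqNatural}
m(E_n)\to0 .
\end{equation}

Fix $K\in E_n$. Consider the equivalence relation on $Z$ generated by the supports of the $3$-cycles that lie in $K\cap A$. Then $K$ contains the alternating group of every class. Call a pair of points \emph{split} if they lie in the same $Z_v$ but in different classes.

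There are two disjoint split pairs. Otherwise at most one $Z_v$ would contain several classes, and these classes would be $\{\omega\}$ and $Z_v\setminus\{\omega\}$ for some $\omega$. Then $K$ would contain $A$ or its maximal subgroup $A_\omega$, which contradicts $K\in E_n$.

Now divide each $Z_v$, independently and uniformly at random, into parts $Z_v'$ and $Z_v''$ with $|Z_v'|=\lfloor|Z_v|/2\rfloor$. Then choose independent uniform elements
$$h'\in A'=\prod_v\Alt(Z_v'),\qquad h''\in A''=\prod_v\Alt(Z_v'').$$
With probability at least $3^{-4}$, the first split pair lies in a part $Z_v'$ and the second lies in a part $Z_w''$. In that case $K$ contains neither $A'$ nor $A''$. So $h'\notin K$ and $h''\notin K$ with probability at least $3^{-4}/4=1/324$.

If $h'h''\notin K$, then $h'\notin K$ or $h''\notin K$. Integrating over $K$ and using \eqref{EqMeasure}, we obtain
$$\frac{m(E_n)}{324}\le\mathbb E\,m\{K:h'\notin K,\ h''\notin K\}\le\mathbb E\big[\psi(h')+\psi(h'')-\psi(h'h'')\big].$$
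The elements $h',h''\in A_n(F)$ have disjoint supports. So the right side tends to zero by Definition \ref{DefLinear}. This proves \eqref{EqNatural}.

(2) Each group $A_\omega$ is its own normalizer in $A$. Hence the set of $K$ that are normalized by an element of $F\setminus K$ lies in every $E_n$, and is null. Since $F$ is arbitrarily large, almost every $K$ is its own normalizer in $G$. Thus $\supp(g)=\{K:g\notin K\}$ up to a null set, and $m(\supp(g))=\psi(g)$. Almost all orbits are infinite by Lemma \ref{LemNormal}(3).

(3) Let $a,b,B,\gamma$ be as in Definition \ref{DefFull}(ii). Approximate $B$ in measure by a compact open set $B'$, and replace $B$ by $B'\setminus(aB'\cup bB'\cup a^{-1}bB')$. This changes $\gamma$ on a set of arbitrarily small measure. So we may assume that $B$ is compact and open.

Then $B=\{K:K\cap F\in\mathcal B\}$ for some $F=H_j$ containing $a$ and $b$, and some family $\mathcal B$ of proper subgroups of $F$. The families $\mathcal B$, $a\mathcal Ba^{-1}$ and $b\mathcal Bb^{-1}$ are disjoint. Put $C=\{\omega\in Z:F_\omega\in\mathcal B\}$. The sets $C,aC,bC$ are disjoint, so the product $h_n$ of the $3$-cycles $(\omega,a\omega,b\omega)$, $\omega\in C$, is an element of $A$.

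Let $K\notin E_n$. If $A\le K$, then both $h_n$ and $\gamma$ fix $K$. Otherwise $K\cap A=A_\omega$ for some $\omega$, and $K\cap F=F_\omega$. The map $\gamma$ conjugates $K$ by an element $f\in\{e,a,ba^{-1},b^{-1}\}$ determined by $K\cap F$. By construction $h_n\omega=f\omega$ for the same $f$. Hence $f^{-1}h_n\in K$, and $h_nKh_n^{-1}=\gamma K$. So $h_n$ agrees with $\gamma$ outside $E_n$, and \eqref{EqNatural} completes the proof.
\end{proof}

\begin{remark}\label{RemMeasure}
Three further properties follow from the construction of $m$.

(1) $m(X)\le\limsup_n\sum_vc_{n,v}d_v$.

(2) $m$ is carried by limit points of sequences of stabilizers $(H_n)_{\omega_n}$.

(3) Suppose that $G=D(N)$ with $N\in\mathcal S$, and that the chain of $G$ consists of the commutator subgroups of the chain of $N$. Then every element of $N$ preserves $m_n$ for large $n$, and so preserves $m$.
\end{remark}

\section{Formula for the Character}\label{SecFormula}

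Throughout this section $G$ is a non-trivial alternating limit. A character $\varphi\ne1$ is called \emph{prime} if it is not the product of two characters different from $1$.

Let $\mathcal C$ be the set of real functions $\psi$ on $G$ such that $e^{-t\psi}$ is a character for every $t>0$. This is a convex cone, closed under pointwise limits. Expanding the exponential shows that it contains $1-\varphi$ for every character $\varphi$. It also contains $g\mapsto m(\supp(g))$ for every measure preserving action with supports of finite measure; see the beginning of Section \ref{SecIndec}. We say that $\psi\in\mathcal C$ \emph{has no jumps} if $\psi-c(1-\varphi)\notin\mathcal C$ for all $c>0$ and all characters $\varphi\ne1$.

\begin{proposition}\label{PropFactor}
Let $\chi$ be an indecomposable character such that the set $\Sigma=\{g:\chi(g)\ne0\}$ generates $G$. Then $\chi=e^{-\psi}\prod_i\varphi_i$, where $\psi\in\mathcal C$ has no jumps and the $\varphi_i$ are at most countably many indecomposable prime characters.
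\end{proposition}

\begin{proof}
(1) Choose numbers $\varepsilon_g>0$ so that the functional
$$\Delta(\varphi)=\sum_{g\in\Sigma}\varepsilon_g\log\frac1{|\varphi(g)|}$$
has a finite value $a$ at $\chi$. It turns products into sums. By dominated convergence, it is continuous on the set of characters with $|\varphi|\ge|\chi|$.

The group $G$ is perfect and is generated by the conjugation invariant set $\Sigma$. So it is generated by the commutators $[g,x]$ with $g\in\Sigma$, $x\in G$. In the GNS representation of a character $\varphi$ we have $\|\pi([g,x])-1\|_2\le2\|\pi(g)\pm1\|_2$ for both signs. This gives $1-\varphi([g,x])\le4(1-|\varphi(g)|)$. By subadditivity, there are constants $C_h$ such that
\begin{equation}\label{EqDelta}
1-\varphi(h)\le C_h\Delta(\varphi)\qquad\mbox{and}\qquad\psi(h)\le C_h\Delta(e^{-\psi})
\end{equation}
for all $h\in G$, all characters $\varphi$ and all $\psi\in\mathcal C$. The second inequality is obtained by applying the first to $e^{-t\psi}$ and letting $t\to0$. In particular, $\Delta(\varphi)=0$ only for $\varphi=1$.

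(2) Call a \emph{factorization} any identity $\chi=e^{-\psi}\prod_{i\ge1}\varphi_i$ in which $\psi\in\mathcal C$ and the $\varphi_i$ are characters, possibly equal to $1$, with $\Delta(\varphi_1)\ge\Delta(\varphi_2)\ge\cdots$. In a factorization, $\Delta(\varphi_i)\le a/i$. By \eqref{EqDelta}, the function $\Psi=\psi+\sum_i(1-\varphi_i)$ satisfies $\Psi(h)\le C_ha$.

We claim that some factorization minimizes $\sum_i\Delta(\varphi_i)^2$. Take a minimizing sequence along which $\Psi$ and each $\varphi_i$ converge pointwise, and keep the same letters for the limits. For every $j$ the function $\Psi-\sum_{i\le j}(1-\varphi_i)$ is a limit of elements of $\mathcal C$. Hence $\psi=\Psi-\sum_i(1-\varphi_i)$ lies in $\mathcal C$. Every factorization can be written as
$$\chi=e^{-\Psi}\prod_i\varphi_ie^{1-\varphi_i}.$$
At a fixed $h$, the $i$-th factor is $1+O(i^{-2})$, uniformly over all factorizations. So this identity passes to the limit. The sum $\sum_i\Delta(\varphi_i)^2$ passes to the limit because its terms are at most $a^2/i^2$. This proves the claim.

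(3) Fix a minimizing factorization. Choose independent random indecomposable characters $\varphi_i'$ with $\mathbb E\,\varphi_i'=\varphi_i$. Almost surely $\sum_i(1-\varphi_i')$ converges, and $e^{-\psi}\prod_i\varphi_i'$ is a random character with mean $\chi$. As $\chi$ is indecomposable, this character equals $\chi$ almost surely. The same argument, with only one factor replaced, shows that $\varphi_i'=\varphi_i$ on $\Sigma$ almost surely. Hence $\Delta(\varphi_i')=\Delta(\varphi_i)$, and we may assume that all $\varphi_i$ are indecomposable.

Each $\varphi_i\ne1$ is prime, since splitting it would decrease the sum of squares. We discard the factors equal to $1$.

Finally, suppose that $\psi-c(1-\varphi)\in\mathcal C$ with $c>0$. Then, for some character $\chi'$,
$$\chi=e^{-c(1-\varphi)}\chi'=\sum_{j\ge0}\frac{e^{-c}c^j}{j!}\,\varphi^j\chi' .$$
Indecomposability gives $\chi=\chi'=\varphi\chi'$. So $\varphi=1$ on $\Sigma$, and therefore on $G$.
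\end{proof}

We now identify the two kinds of factors.

\begin{proposition}\label{PropPrime}
Let $\varphi$ be an indecomposable prime character such that $\{g:\varphi(g)\ne0\}$ generates $G$. Then one of the following holds.

(1) $\varphi(g)=\prod_j\theta(g|_{Y_j})$ for a reduced Thoma character $\theta$ and actions $Y_j$ of type {\rm(A)}.

(2) $\varphi(g)=\mu(\Fix(g))$ for an action of type {\rm(B)}, constructed as in Section \ref{SecFull}.
\end{proposition}

\begin{proof}
Take $w_n$ and $T_n$ from Lemma \ref{LemErgodic}(2), applied to $\varphi$.

\smallskip
{\it Case 1: $(T_n)$ fails to be $F$-small for some finite subgroup $F$.} Then there are $g\in F$, $\delta>0$ and, along a subsequence, $\tau^n\in T_n$ and $v_n\in V_n$ such that $g_{v_n}\ne e$ and $k(\tau^n_{v_n})\ge\delta d_{v_n}$. Pass to a further subsequence so that Lemma \ref{LemLarge} applies to $\tau^n_{v_n}$, with limit $\theta$, and so that this factor and the product of the remaining factors of $\tau^n$ both converge on $G$.

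The product of the two limits is $\varphi$. By \eqref{EqThoma}, the first limit has modulus less than one at $g$. Since $\varphi$ is prime, the second limit is $1$. Thus $\varphi(h)=\lim_n\theta(h_{v_n})$ for all $h\in G$.

Let $Y$ be a non-principal ultraproduct of the sets $\Omega_{v_n}$. Then $G$ acts on $Y$ and $\varphi(h)=\theta(h|_Y)$. Elements with $\varphi(h)\ne0$ have finite support in $Y$, and they generate $G$. So the action is finitary and has at most countably many non-trivial orbits $Y_j$. They have type (A) by Lemma \ref{LemFinitary}. Since $\theta$ is multiplicative over cycles, we obtain (1).

\smallskip
{\it Case 2: $(T_n)$ is $F$-small for every $F$.} By Corollary \ref{CorSmall}, $\Phi_\tau\to\varphi$ pointwise, uniformly in $\tau\in T_n$. In particular, $\varphi\ge0$. The proper subgroup $\{\varphi=1\}$ cannot contain a generating set, so there is $g$ with $0<\varphi(g)<1$.

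Regard $\Phi_\tau$ as a product of factors $\fix(h_v)$, with multiplicities. Choose one factor, with index $v(\tau)$, whose value at $g$ is smallest, and write
$$\Phi_\tau(h)=\fix(h_{v(\tau)})\,\Phi_\tau'(h).$$
We claim that $\Phi_\tau'\to1$ pointwise, uniformly in $\tau\in T_n$. If not, there is a sequence of characters $\tau$ along which both terms converge and the limit of $\Phi_\tau'$ is not $1$. Since $\varphi$ is prime, $\fix(g_{v(\tau)})\to1$. So all the factors tend to one at $g$, uniformly. We can then divide them into two groups whose products at $g$ both tend to $\varphi(g)^{1/2}$. In the limit this contradicts primality.

The function $\Phi_\tau'$ is the proportion of fixed points in a Cartesian product of sets $\Omega_v$. A tuple that is fixed by $F$ is also fixed by $A_n(F)$. Hence
$$1-\Phi_\tau'(h)\le\sum_{f\in F}(1-\Phi_\tau'(f))\qquad\mbox{for all }h\in A_n(F),$$
and the right side tends to zero. Using Corollary \ref{CorSmall} again, we get
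$$1-\varphi(h)=\sum_{\tau\in T_n}w_n(\tau)\big(1-\fix(h_{v(\tau)})\big)+o(1)$$
uniformly in $h\in A_n(F)$. Thus $1-\varphi$ is asymptotically linear, with $\sum_vc_{n,v}d_v\le1$.

Proposition \ref{PropFull} gives a full action $(X,\mu)$ with $0<\mu(X)\le1$ and
$$\varphi(g)=1-\mu(X)+\mu(\Fix(g)).$$
As $\varphi\ne1$ is indecomposable, $\mu(X)=1$. Suppose that $X$ is the union of two disjoint invariant sets of positive measure. By indecomposability, every $g\in G$ moves the same proportion of each. But by fullness, elements of $G$ approximate a map $\gamma$ whose support has positive measure and lies in the first set. This is impossible, so $\mu$ is ergodic.
\end{proof}

\begin{proposition}\label{PropDivisible}
If $\psi\in\mathcal C$ has no jumps, then $\psi(g)=m(\supp(g))$ for an action of type {\rm(C)}, constructed as in Section \ref{SecFull}.
\end{proposition}

\begin{proof}
Since $\psi=\lim_{t\to0}(1-e^{-t\psi})/t$, we have
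$$\psi|_{H_n}=\sum_{\tau\ne1}w_n(\tau)(1-\tau),\qquad w_n(\tau)\ge0 .$$
For all $g\in G$ and $\delta>0$, the $w_n$-mass of $\{\tau:\operatorname{Re}\tau(g)\le1-\delta\}$ tends to zero. Indeed, suppose that it is at least $c>0$ along a subsequence. Let $\varphi_n$ be the $w_n$-average of these characters. Then $\psi-c(1-\varphi_n)$ is a non-negative combination of the functions $1-\tau$, so $\exp(-t(\psi-c(1-\varphi_n)))$ is a character of $H_n$. A limit point $\varphi$ of $(\varphi_n)$ satisfies $\varphi(g)\le1-\delta$ and $\psi-c(1-\varphi)\in\mathcal C$. This is excluded.

By a diagonal argument there are sets $T_n$, whose complements have $w_n$-mass tending to zero, such that $\tau(g)\to1$ uniformly in $\tau\in T_n$ for each $g$. By Lemma \ref{LemLarge} and \eqref{EqThoma}, $(T_n)$ is $F$-small for every finite subgroup $F$. Put
$$t_\tau(h)=\sum_v\frac{k(\tau_v)}{d_v}\,|\supp(h_v)| .$$
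All the following estimates are uniform in $\tau\in T_n$ and $h\in A_n(F)$.

For $g\in F$, the proof of Corollary \ref{CorSmall} gives $|\tau(g)|\le\prod_v(1-u_v/2)$, where $u_v=1-\fix(g_v)^{k(\tau_v)}$. So $\sum_vu_v\to0$, and \eqref{EqLower} yields $t_\tau(g)\to0$. Consequently
\begin{equation}\label{EqT}
t_\tau(h)\le\sum_{g\in F}t_\tau(g)\to0 .
\end{equation}
Lemma \ref{LemSmall} now gives $1-\tau(h)=(1+o(1))\,t_\tau(h)$. Therefore
$$\psi(h)=(1+o(1))\sum_{\tau\in T_n}w_n(\tau)t_\tau(h)+o(1).$$
Taking $h\in F$ and using \eqref{EqT}, we see that the sum is bounded on $A_n(F)$, uniformly in $n$. Hence $\psi$ is asymptotically linear, with $c_{n,v}=\sum_{\tau\in T_n}w_n(\tau)k(\tau_v)/d_v$.

Proposition \ref{PropFull} gives a full action with $\psi(g)=m(\supp(g))$. An invariant set of finite measure $c>0$ would contribute to $\psi$ a summand $c(1-\varphi)$ with $\varphi\ne1$. Its complement would contribute an element of $\mathcal C$. Since $\psi$ has no jumps, the action has type (C).
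\end{proof}

\section{Indecomposability and the Proof of the Main Theorem}\label{SecIndec}

We return to a general group in $\mathcal S$. Each factor in \eqref{EqMain} is a character of $N$. For Thoma characters this holds because a conjugation invariant character of a normal subgroup, extended by zero, is a character. For the other factors, note that $g\mapsto m(B\cap\Fix(g))$ is positive-definite for every set $B$ of finite measure, being an integral of indicators of subgroups. Hence so is $e^{-m(B\cap\supp(g))}$, and we may let $B$ increase to $X$.

Call a character \emph{multiplicative} if $\chi(gh^{(n)})\to\chi(g)\chi(h)$ in probability for all $g,h$. Such a character is indecomposable by Lemma \ref{LemErgodic}(1). Asymptotic multiplicativity serves the same purpose in \cite{DM13}.

\begin{proposition}\label{PropIndec}
Every function $\chi$ described in Theorem \ref{ThmMain} is a multiplicative character of $G$.
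\end{proposition}

\begin{proof}
Put $M=D(N)$ and $M_n=D(N\cap H_n)$, and let $g,h\in N$. By Lemma \ref{LemNormal}(2), we may take $h^{(n)}=xhx^{-1}$ with $x$ uniform in $M_n$.

(1) We claim that in any full action, for each set $B\subset\supp(g)$ of finite measure,
\begin{equation}\label{EqCancel}
\mathbb E\,m\big(B\cap\Fix(gh^{(n)})\big)\to0 .
\end{equation}
For $z\in B$ put $z'=g^{-1}z\ne z$. The equality $gh^{(n)}z=z$ means that $h(x^{-1}z)=x^{-1}z'$. Given $x^{-1}z$, the point $x^{-1}z'$ is uniformly distributed on a set of size $|(M_n)_zz'|$. So it suffices to show that the orbit $M_zz'$ is infinite for almost every $z\in B$.

Fix $a,b\in M$. The set of $z\in B$ for which $z,z',az',bz'$ are distinct is a countable union of sets $B_0$ such that $B_0$, $g^{-1}B_0$, $ag^{-1}B_0$, $bg^{-1}B_0$ are disjoint. Definition \ref{DefFull}(ii), applied to $g^{-1}B_0$, shows that $az'\in M_zz'$ for almost every $z\in B_0$. Since $Mz'$ is infinite, so is $M_zz'$.

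(2) Consider an action of type (B). We have
$$\mu(\Fix(gh^{(n)}))=\mu\big(\Fix(g)\cap x\Fix(h)\big)+\mu\big(\supp(g)\cap\Fix(gh^{(n)})\big).$$
The second term tends to zero in probability by \eqref{EqCancel}. By Lemma \ref{LemNormal}(3), the ergodic action of $M$ is weakly mixing. The mean ergodic theorem, applied to the action and to its square, shows that the first term has mean tending to $\mu(\Fix(g))\mu(\Fix(h))$ and variance tending to zero.

(3) Consider an action of type (A) or (C), with the corresponding factor of \eqref{EqMain}. If $m(\supp(g))=\infty$, then $m(\supp(gh^{(n)}))\to\infty$ in probability by \eqref{EqCancel}. So the factor tends to zero at $gh^{(n)}$, as required; in type (A) we use \eqref{EqThoma}. If only $h$ has support of infinite measure, then so does $gh^{(n)}$, and both sides vanish.

If both supports have finite measure, then $\mathbb E\,m(\supp(g)\cap x\supp(h))\to0$ by the mean ergodic theorem, since $L^2(m)$ has no non-zero $M$-invariant vectors. In type (C) this gives $m(\supp(gh^{(n)}))\to m(\supp(g))+m(\supp(h))$ in probability. In type (A) the two supports are disjoint with probability tending to one. So the factor is multiplicative in both cases.

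(4) Homomorphisms to $\{\pm1\}$ are multiplicative, and so are finite products of multiplicative characters. Write an infinite product as $\chi=\chi_r\chi_r'$, where $\chi_r$ is the product of the first $r$ factors. If $\chi(g)\chi(h)=0$, we use $|\chi|\le|\chi_r|$ and let $r\to\infty$. Otherwise $\chi_r'(g)$ and $\chi_r'(h)$ tend to one. By subadditivity, $\chi_r'(gh^{(n)})$ then tends to one uniformly in $n$ and $x$. Thus $\chi$ is multiplicative on $N$.

(5) By Lemma \ref{LemNormal}(2), $\chi|_N$ is $G$-invariant, so its extension by zero is a character of $G$. If exactly one of $g,h\in G$ lies in $N$, then $\chi(gh^{(n)})=0=\chi(g)\chi(h)$. If neither does, then $gh^{(n)}\notin N$ with probability tending to one, by Lemma \ref{LemNormal}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
One direction is Proposition \ref{PropIndec}. Conversely, let $\chi$ be an indecomposable character of $G$. Let $M$ be the subgroup generated by $\{g\in D(G):\chi(g)\ne0\}$. By Lemma \ref{LemNormal}(4), $M=D(N)$ for a normal subgroup $N$ with $G/N$ centerless.

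By Lemmas \ref{LemNormal}(2) and \ref{LemErgodic}(1), the restriction $\chi|_M$ is indecomposable. Propositions \ref{PropFactor}, \ref{PropPrime} and \ref{PropDivisible} express it in the form \eqref{EqMain}, with $\rho=1$ and with actions of $M$. If $M$ is trivial, we take the empty product.

These actions extend to $N$. For types (B) and (C), this is Remark \ref{RemMeasure}(3). For type (A), the kernel of $M\to\Alt(Y_j)$ is normal in $N$, by Lemma \ref{LemNormal}(1) applied to $N$. So $N$ acts on $\Alt(Y_j)$ by automorphisms, and $\operatorname{Aut}(\Alt(Y_j))=\Sym(Y_j)$.

By Proposition \ref{PropIndec}, the extended actions define an indecomposable character $\tilde\chi$ of $G$. It agrees with $\chi$ on $D(G)$, since both vanish on $D(G)\setminus M$. The quotient $G/D(G)$ is an elementary abelian $2$-group. Integrating over its compact dual group, we get
$$\int\rho\chi\,d\rho=1_{D(G)}\chi=1_{D(G)}\tilde\chi=\int\rho\tilde\chi\,d\rho .$$
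Both integrals are decompositions into indecomposable characters. Such a decomposition is unique, so $\chi=\rho\tilde\chi$ for some homomorphism $\rho:G\to\{\pm1\}$.
\end{proof}

\section{Invariant Random Subgroups}\label{SecIRS}

\begin{proof}[Proof of Theorem \ref{ThmIRS}]
Every normal subgroup $N$ of $G$ is perfect, has centerless quotient, and has no action of type (A). Consider a random subgroup as in the statement. Its law $\nu$ is $N$-invariant. It is also $G$-invariant, because $N\cap H_n$ is a direct factor of $H_n$. Its character vanishes outside $N$ and equals $\prod_i\mu_i(\Fix(g))\,e^{-m(\supp(g))}$ on $N$.

By Theorem \ref{ThmMain}, these functions are exactly the indecomposable characters. The image of $\nu\mapsto\chi_\nu$ is compact and convex, so the map is onto. It remains to prove that it is injective, since an affine bijection matches extreme points.

Fix $g\ne e$. Let $s_n(g)$ be the least size of a non-empty set $\supp(g_v)$, $v\in V_n$. Then $s_n(g)\to\infty$. Otherwise the normal closure of $g$ would act non-trivially, by finitary permutations, on an ultraproduct of sets $\Omega_{v_n}$. It would then map onto $\Alt(\mathbb N)$ by Lemma \ref{LemFinitary}.

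Write $A_n(g)=A_n(\langle g\rangle)$, and let $\chi[A]$ denote the average of a character $\chi$ over a finite subgroup $A$. This average is non-negative. We claim that
\begin{equation}\label{EqAverage}
\chi(g)\le\chi[A_n(g)]+o(1)
\end{equation}
for every character $\chi$ of $G$. Fix $\varepsilon>0$, and let $T_n$ be the set of irreducible characters of $H_n$ with $|\tau(g)|\ge\varepsilon$. By Lemma \ref{LemLarge} and \eqref{EqThoma}, the sequence $(T_n)$ is $\langle g\rangle$-small. We have $\Phi_\tau(h)\ge\Phi_\tau(g)$ for $h\in A_n(g)$. So Corollary \ref{CorSmall} gives $\operatorname{Re}\tau(g)\le\tau[A_n(g)]+o(1)$ uniformly on $T_n$. For the other irreducible characters, $\operatorname{Re}\tau(g)\le\tau[A_n(g)]+\varepsilon$. Averaging over $\tau$ proves \eqref{EqAverage}.

Let $\nu$ be an invariant random subgroup. Then $\chi_\nu[A]=\int[A:A\cap K]^{-1}d\nu(K)$. If every proper subgroup of $A$ has index at least $s$, it follows that
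$$0\le\chi_\nu[A]-\nu\{K:A\le K\}\le1/s .$$
This applies to any group generated by alternating groups of degree at least $s\ge5$.

Take $A=A_n(g)$ and use \eqref{EqAverage}. We find that the event $\{A_n(g)\le K\}$ differs from the larger event $\{g\in K\}$ by a set whose measure tends to zero. Now let $S\subset G\setminus\{e\}$ be finite, and let $B_n$ be the group generated by the $A_n(g)$, $g\in S$. Then
$$\nu\{K:S\subset K\}=\lim_n\nu\{K:B_n\le K\}=\lim_n\chi_\nu[B_n].$$
By inclusion and exclusion, the numbers on the left determine $\nu$.
\end{proof}

\section{Full Groups of Arbitrary Bratteli Diagrams}\label{SecBratteli}

Let $B$ be a Bratteli diagram with levels $V_n$ and path space $X_B$. Let $\Omega_v$ be the set of finite paths from the root to $v$. The group $H_n=\prod_{v\in V_n}\Sym(\Omega_v)$ acts on $X_B$ by changing the first $n$ edges, and the full group is $G=\bigcup_nH_n$. Its orbits are the tail classes. The size of the $H_n$-orbit of a path is a continuous function of the path and does not decrease with $n$. If all tail classes are infinite, it therefore tends to infinity uniformly, and $G\in\mathcal S$.

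\begin{proof}[Proof of Theorem \ref{ThmBratteli}]
For an open invariant set $U$, let $G(U)$ be the normal subgroup of elements supported in $U$. The quotient $G/G(U)$ is centerless. Indeed, if $g$ moves a point outside $U$, then so does its commutator with a suitable $3$-cycle. The orbits of $D(G(U))$ in $U$ are the tail classes.

Every invariant Radon measure on $U$ defines a full action of $G(U)$. To see this, note that the set $B$ in Definition \ref{DefFull}(ii) may be taken compact and open, as in the proof of Proposition \ref{PropFull}. Then $\gamma$ itself belongs to $D(G(U))$. So the listed functions are indecomposable characters by Proposition \ref{PropIndec}.

Conversely, let $\chi$ be indecomposable, and let $M$ be the subgroup used in the proof of Theorem \ref{ThmMain}. Write $M_n=M\cap D(H_n)=\prod_{v\in W_n}\Alt(\Omega_v)$. The sets of paths passing through $W_n$ increase to an open invariant set $U$. Supports are compact, so $M=G(U)\cap D(G)$.

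The map $x\mapsto M_x$ from $X_B$ to $\Sub(M)$ is continuous, because fixed point sets are clopen. It takes the value $M$ exactly outside $U$, and it is injective on $U$. So it identifies $U$, equivariantly and homeomorphically, with a closed subset of $\Sub(M)\setminus\{M\}$.

If an infinite path $x_n$ extends a finite path $\omega_n$ of length $n$, then $(M_n)_{\omega_n}=M_n\cap M_{x_n}$. By compactness, every limit point of such stabilizers has the form $M_x$. So Remark \ref{RemMeasure}(2) shows that the measures $\mu_i$ and $m$ constructed for $\chi|_M$ are Radon measures on $U$. The stabilizers of the points of the sets $Y_j$ in Proposition \ref{PropPrime} are also such limit points. Hence each $Y_j$ is isomorphic to a tail class in $U$ on which $M$ acts by finitary permutations. This class meets every compact subset of $U$ in a finite set.

The last paragraph of the proof of Theorem \ref{ThmMain}, applied to these actions of $G(U)$, now gives the result.
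\end{proof}

\begin{remark}
For a simple diagram, $U$ is empty or equal to $X_B$. By compactness there are no sets $Y_j$ and $m=0$. Infinitely many measures $\mu_i$ give the regular character. We recover the formula conjectured in \cite{DM13} and proved in \cite{DM26}.
\end{remark}

\begin{remark}
The new factors already occur for a stationary diagram with two vertices $w,v$. Suppose that between consecutive levels there are three edges from $w$ to $w$, one edge from $w$ to $v$, and $q\in\{1,2,3\}$ edges from $v$ to $v$. The only invariant probability measure $\mu$ is carried by the paths that stay at $w$. The other paths form the only non-trivial open invariant set $U$. Up to a scalar, $U$ has one invariant Radon measure $m$, and it is infinite.

Up to signs, the indecomposable characters are the regular character, the powers $\mu(\Fix(g))^k$ with $k=0,1,\ldots$, and one further family vanishing outside $G(U)$. For $q=1$ we have $G(U)\cong S(\infty)$, and the family consists of the Thoma characters. For $q=2$ and $q=3$ it consists of the functions $e^{-t\,m(\supp(g))}$, $t\ge0$.
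\end{remark}

\end{document}
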